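\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dist}{\operatorname{dist}}

\title{On the number of finite quotients of Euclidean buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We count finite complexes of bounded valence that are covered by thick irreducible Euclidean buildings of dimension $r\ge2$. We show that at most $\exp\bigl(Cn(\log n)^{1/r}(\log\log n)^2\bigr)$ of them have $n$ chambers. Their number is thus $n^{o(n)}$, whereas in dimension one it is factorial. The building may be exotic and may vary with the complex, and nothing is assumed about injectivity radii.

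We attach to every chamber a few random centres in two opposite directions. A flat of size $R$ joining two centres contains about $R^r$ chambers, but the weights with which these chambers see a centre have only $O(R)$ orders of magnitude. Consequently few pairs of centres are used, and this gives a short description of the complex.

\medskip
\noindent\textbf{R\'esum\'e. Sur le nombre de quotients finis d'immeubles euclidiens.}
Nous montrons que le nombre de complexes \`a $n$ chambres, de valence born\'ee et rev\^etus par un immeuble euclidien \'epais irr\'eductible de dimension au moins deux, est au plus $n^{o(n)}$. L'immeuble peut \^etre exotique et d\'ependre du complexe.
\end{abstract}

\section{Introduction}

Let $r\ge2$ and $D$ be integers. By an \emph{$(r,D)$-complex} we mean a finite cell complex $X=\Gamma\backslash\Delta$, where $\Delta$ is a thick Euclidean building of irreducible type and dimension $r$ in which every vertex lies in at most $D$ chambers, and $\Gamma$ is a group of automorphisms acting freely on $\Delta$. We denote by $N_{r,D}(n)$ the number of isomorphism classes of $(r,D)$-complexes with at most $n$ chambers.

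\begin{theorem}\label{thm:main}
There is a constant $C=C(r,D)$ such that for all sufficiently large $n$,
$$
N_{r,D}(n)\le\exp\bigl(C\,n\,(\log n)^{1/r}(\log\log n)^2\bigr).
$$
In particular,
$$
\lim_{n\to\infty}\frac{\log\bigl(1+N_{r,D}(n)\bigr)}{n\log n}=0 .
$$
\end{theorem}

The basic examples are the connected finite $2$-complexes in which every vertex link is the incidence graph of a projective plane of order $q$. Their universal covers are $\widetilde A_2$-buildings. They include the two-dimensional Ramanujan complexes of \cite{LSV}, as well as quotients of buildings that do not come from algebraic groups \cite{CMSZ}.

Such complexes are higher-dimensional counterparts of regular graphs, and it is a well-known problem to find a random model for high-dimensional expanders of bounded degree (see \cite{Lub}). A random regular graph with $n$ edges carries an amount of entropy of order $n\log n$, even after its labels are forgotten. By Theorem~\ref{thm:main}, no probability distribution on $(r,D)$-complexes does so.

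The bound obtained by listing all gluings, as in the count of hyperbolic manifolds in \cite{BGLM}, is $n^{Cn}$. We know of no earlier improvement that holds for all $(2,D)$-complexes. For Bruhat--Tits buildings, and so whenever $r\ge3$, one expects far smaller bounds from arithmeticity and the congruence subgroup conjecture (see \cite{Gol}). These tools do not apply to exotic buildings, and we do not use them.

\begin{corollary}\label{cor:subgroups}
Let $\Gamma$ act freely and cocompactly on a locally finite thick irreducible Euclidean building of dimension $r\ge2$. There is $C=C(\Gamma)$ such that, for large $m$, the number of subgroups of index $m$ in $\Gamma$ is at most $\exp\bigl(Cm(\log m)^{1/r}(\log\log m)^2\bigr)$.
\end{corollary}

The proof also shows that the chamber graphs of any sequence of type-preserving quotients, with sizes tending to infinity, have combinatorial cost one in the sense of Elek \cite{Elek}. Proposition~\ref{prop:sparse} is a quantitative form of this statement.

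Several of the ideas have precedents. That small cost limits the number of finite models is the principle behind the inequality between sofic dimension and cost of Dykema, Kerr and Pichot \cite{DKP}. Ab\'ert, Gelander and Nikolov \cite{AGN} used commuting elements to rewire finite graphs. The closest work is that of Fr\k{a}czyk, Mellick and Wilkens \cite{FMW} and Mellick \cite{Mel}, who proved fixed price one for higher rank groups. From them we take the idea that, in higher rank, two sparse random centres share a large wall. Fixed price concerns free actions, which correspond to quotients whose injectivity radius is large at most points. The new ingredient here is the pair of Lemmas~\ref{lem:mid} and~\ref{lem:area}. They work directly in the finite quotient, however large balls of the building are folded into it.

The groups in Corollary~\ref{cor:subgroups} have property (T). We do not decide whether all Kazhdan groups have subgroup growth $m^{o(m)}$, or whether Theorem~\ref{thm:main} extends to all high-dimensional expanders of bounded degree: our argument needs flats. Nor do we claim that the bound is sharp.

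Both assumptions on the type of the building are necessary. There are $m^{m/2}e^{O(m)}$ connected cubic graphs with $m$ vertices, $m$ even \cite{Bol}, and all are covered by the same tree. Taking their products with a fixed cubic graph gives factorially many quotients of a reducible building of dimension two.

\section{The steps of the proof}

Throughout, $c_0$ and $C$ denote positive constants that depend only on $r$ and $D$ and may change from line to line. Until Section~\ref{sec:end} we fix an $(r,D)$-complex $X=\Gamma\backslash\Delta$ for which $\Gamma$ preserves types.

\subsection{Chambers and the Weyl distance}

Let $(W,S)$ be the Coxeter system of $\Delta$, let $\ell$ be its length function, and let $\delta$ be the $W$-valued distance between chambers. Every panel of type $s\in S$ lies in $q_s+1$ chambers, where $2\le q_s\le D$ depends only on $s$. There are finitely many possibilities for $W$ and $(q_s)$. We use the following standard facts \cite{AB,Par}.

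\begin{enumerate}
\item[(B1)] If $w=s_1\cdots s_k$ is reduced, then every chamber has exactly $q_w=q_{s_1}\cdots q_{s_k}$ chambers at distance $w$ from it.
\item[(B2)] If $\ell(uv)=\ell(u)+\ell(v)$, then $\delta(x,z)=uv$ if and only if there is a chamber $y$ with $\delta(x,y)=u$ and $\delta(y,z)=v$. This chamber is unique and lies in every apartment containing $x$ and $z$.
\item[(B3)] The number of chambers $z$ with $\delta(x,z)=u$ and $\delta(y,z)=v$ depends only on $u$, $v$ and $\delta(x,y)$.
\end{enumerate}

Let $V$ be the set of chambers of $X$, and put $n=|V|$. The \emph{chamber graph} $G$ has vertex set $V$, two chambers being joined when they share a panel. It is connected and has degree at most $d=(r+1)D$. Since $\Gamma$ acts freely and preserves types, every proper residue of $\Delta$ injects into $V$.

Let $\Omega_w$ be the set of $\Gamma$-orbits of pairs of chambers $(\tilde x,\tilde y)$ of $\Delta$ with $\delta(\tilde x,\tilde y)=w$. For $x,y\in V$ put
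$$
T_w(x,y)=q_w^{-1}\,\#\{\text{elements of $\Omega_w$ lying over }(x,y)\}.
$$
The matrix $T_w$ is stochastic, and so is its transpose $T_{w^{-1}}$. By (B2), $T_{uv}=T_uT_v$ whenever the lengths add. The number
$$
\tau(w)=\tfrac1n\operatorname{tr}T_w
$$
is the probability that the two chambers of a uniformly chosen element of $\Omega_w$ have the same image in $V$.

\subsection{Return probabilities}

The next estimate follows from property (T) for Euclidean buildings (see \cite{Opp} and the references there). We include the argument in order to have uniform constants.

\begin{lemma}\label{lem:return}
For every $w\in W$ we have $\tau(w)\le\frac1n+Ce^{-c_0\ell(w)}$.
\end{lemma}

\begin{proof}
Let $E_s\subset\ell^2(V)$ be the space of functions that are constant on the chambers of each panel of type $s$. The intersection of all the $E_s$ consists of the constants. For $s\ne s'$, let $\gamma_{ss'}$ be the cosine of the angle between $E_s$ and $E_{s'}$, taken modulo their intersection, and put $\gamma_{ss}=0$.

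The space $\ell^2(V)$ splits over the residues of type $\{s,s'\}$. Each of these is a generalized $m$-gon with parameters $a=q_s$ and $b=q_{s'}$, where $m=m_{ss'}\in\{2,3,4,6\}$. Thus $\gamma_{ss'}$ is the second singular value of its normalized incidence matrix. By \cite{FH},
$$
(a+1)(b+1)\,\gamma_{ss'}^2=0,\quad a,\quad a+b,\quad a+b+\sqrt{ab}
$$
for $m=2,3,4,6$ respectively, and $a=b$ when $m=3$. As $(a-1)(b-1)>0$, we have $a+b<\frac12(a+1)(b+1)$. Together with $\sqrt{ab}\le\frac12(a+b)$, this gives $\gamma_{ss'}<\cos(\pi/m)$ for $m\ge3$.

Since $W$ is affine, the matrix with zero diagonal and off-diagonal entries $\cos(\pi/m_{ss'})$ has spectral radius one. Hence the matrix $I-(\gamma_{ss'})$ is positive definite, with least eigenvalue $\kappa\ge c_0$. Kassabov's theorem on subspace arrangements \cite{Kas} states that in this situation
$$
\dist\Bigl(f,\bigcap_sE_s\Bigr)^2\le\kappa^{-1}\sum_s\dist(f,E_s)^2
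\qquad\text{for every }f .
$$
In particular, a unit vector $f$ of mean zero satisfies $\dist(f,E_s)\ge c_0$ for some $s$.

The proper standard parabolic subgroups of $W$ are finite. So there is $k$, depending only on $W$, such that every reduced word $s_k\cdots s_1$ contains all letters of $S$. Given such a word and a unit vector $f_0$ of mean zero, put $f_j=T_{s_j}f_{j-1}$ and $d_j=\dist(f_{j-1},E_{s_j})$. The operator $T_s$ is the identity on $E_s$ and equals $-1/q_s$ on $E_s^\perp$. Therefore
$$
\|f_j-f_{j-1}\|\le2d_j,\qquad \|f_j\|^2\le\|f_{j-1}\|^2-\tfrac34d_j^2 .
$$
The first inequality gives $\dist(f_0,E_s)\le2\sum_jd_j$ for every $s$, so $\sum_jd_j\ge c_0$. The second then gives $\|f_k\|\le1-c_0$.

Cutting a reduced word for $w$ into blocks of length $k$, we see that $T_w$ has norm at most $Ce^{-c_0\ell(w)}$ on the functions of mean zero. The constants contribute $1$ to its trace.
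\end{proof}

\subsection{Random flats}

Choose $r$ linearly independent, strictly dominant vectors $\lambda_1,\dots,\lambda_r$ in the translation lattice of $W$. For $\mu\in\Z^r$ let $t(\mu)\in W$ be the translation by $\sum_i\mu_i\lambda_i$, and put $|\mu|=\max_i|\mu_i|$. The length of a translation is a norm of its translation vector, and this norm is linear on the dominant cone. Thus
\begin{equation}\label{eq:length}
c_0|\mu|\le\ell(t(\mu))\le C|\mu|,
\end{equation}
and $\ell(t(\mu+\nu))=\ell(t(\mu))+\ell(t(\nu))$ when $\mu$ and $\nu$ have nonnegative entries.

Fix an integer $R\ge2$ with $n\ge R^{2r}$. Put $Q=\{1,\dots,R\}^r$ and define two stochastic matrices by
$$
P^+=\frac1{|Q|}\sum_{\mu\in Q}T_{t(\mu)},\qquad
P^-=\frac1{|Q|}\sum_{\mu\in Q}T_{t(-\mu)} .
$$
By (B1) and \eqref{eq:length},
\begin{equation}\label{eq:support}
P^\pm(x,c)>0\quad\Longrightarrow\quad
P^\pm(x,c)\ge2^{-CR}\ \text{ and }\ \dist_G(x,c)\le CR .
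\end{equation}

Neighbouring chambers have overlapping distributions in at least one of the two directions.

\begin{lemma}\label{lem:overlap}
If $x$ and $y$ are adjacent in $G$, then for some sign $\sigma$,
$$
\sum_{c\in V}\min\{P^\sigma(x,c),P^\sigma(y,c)\}\ge\tfrac12 .
$$
\end{lemma}

\begin{proof}
Lift $x,y$ to chambers $\tilde x,\tilde y$ sharing a panel of type $s$. Suppose that $\ell(sw)<\ell(w)$. By (B2), each $\tilde c$ with $\delta(\tilde x,\tilde c)=w$ is at distance $sw$ from exactly one of the $q_s$ other chambers of this panel. By (B1), each of these chambers occurs equally often. Unless it is $\tilde y$, we also have $\delta(\tilde y,\tilde c)=w$. Projecting to $V$, we get
\begin{equation}\label{eq:overlap}
\sum_c\min\{T_w(x,c),T_w(y,c)\}\ge1-1/q_s\ge\tfrac12 .
\end{equation}

The inequality $\ell(sw)<\ell(w)$ holds exactly when the wall of $s$ separates the fundamental alcove from its image under $w$. If $s$ is the affine simple reflection, this is the case for all $w=t(\mu)$ with $\mu\in Q$. For every other $s\in S$, it is the case for all $w=t(-\mu)$ with $\mu\in Q$. Averaging \eqref{eq:overlap} over $Q$ proves the lemma.
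\end{proof}

Now choose $x\in V$ uniformly, and then choose $c$ and $c'$ independently with laws $P^-(x,\cdot)$ and $P^+(x,\cdot)$. The following lemma says that $x$ is hard to guess from $c$ and $c'$.

\begin{lemma}\label{lem:mid}
Let $m\ge1$, and for each $(c,c')\in V^2$ let $Z(c,c')\subset V$ be a set of at most $m$ chambers. Then
$$
\frac1n\sum_{c,c'}\ \sum_{x\in Z(c,c')}P^-(x,c)P^+(x,c')\le Cm\Bigl(\frac{\log R}{R}\Bigr)^r .
$$
\end{lemma}

\begin{proof}
The left-hand side is the probability that $x\in Z(c,c')$. We realize the random triple in the building. Choose $x\in V$ and $\mu,\nu\in Q$ uniformly and independently, and fix a lift $\tilde x$ of $x$. Then choose $\tilde c$ and $\tilde c'$ uniformly and independently subject to
$$
\delta(\tilde c,\tilde x)=t(\mu),\qquad\delta(\tilde x,\tilde c')=t(\nu).
$$
Put $\lambda=\mu+\nu$, and let $\omega$ be the $\Gamma$-orbit of $(\tilde c,\tilde c')$. By (B2), conditionally on $(\mu,\nu)$, the orbit $\omega$ is uniform in $\Omega_{t(\lambda)}$. Hence, conditionally on $(\lambda,\omega)$, the index $\mu$ is uniform in
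$$
Q_\lambda=\{\alpha\in Q:\lambda-\alpha\in Q\}.
$$
For $\alpha\in Q_\lambda$ let $\tilde x_\alpha$ be the unique chamber with $\delta(\tilde c,\tilde x_\alpha)=t(\alpha)$ and $\delta(\tilde x_\alpha,\tilde c')=t(\lambda-\alpha)$. Its image $x_\alpha\in V$ is determined by $\alpha$, $\lambda$ and $\omega$, and $x=x_\mu$.

Fix $\lambda$ and $\alpha,\beta\in Q_\lambda$. The chambers $\tilde c,\tilde x_\alpha,\tilde x_\beta$ lie in one apartment, so $\delta(\tilde x_\alpha,\tilde x_\beta)=t(\beta-\alpha)$. Conversely, let $(y,z)$ be any pair of chambers of $\Delta$ at distance $t(\beta-\alpha)$. The pairs $(\tilde c,\tilde c')$ for which $(\tilde x_\alpha,\tilde x_\beta)=(y,z)$ are exactly the solutions of
$$
\delta(\tilde c,y)=t(\alpha),\quad\delta(\tilde c,z)=t(\beta),\quad
\delta(y,\tilde c')=t(\lambda-\alpha),\quad\delta(z,\tilde c')=t(\lambda-\beta),
$$
because these conditions imply $\delta(\tilde c,\tilde c')=t(\lambda)$. By (B3), the number of solutions does not depend on $(y,z)$. So if $\omega$ is uniform in $\Omega_{t(\lambda)}$, then the orbit of $(\tilde x_\alpha,\tilde x_\beta)$ is uniform in $\Omega_{t(\beta-\alpha)}$. In particular, $x_\alpha=x_\beta$ with probability $\tau(t(\beta-\alpha))$.

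By Lemma~\ref{lem:return}, \eqref{eq:length} and the assumption $n\ge R^{2r}$, there is $\rho\le C\log R$ such that this probability is at most $2R^{-2r}$ whenever $|\beta-\alpha|>\rho$. Call $\alpha\in Q_\lambda$ \emph{repeated} if $x_\alpha=x_\beta$ for some $\beta\in Q_\lambda$ with $|\beta-\alpha|>\rho$. Conditioning on $(\mu,\nu)$ and summing over $\beta$, we find that $\mu$ is repeated with probability at most $2R^{-r}$.

Now condition on $(\lambda,\omega)$ instead. This determines $Z(c,c')$. Each chamber of $X$ equals $x_\alpha$ for at most $(2\rho+1)^r$ indices $\alpha$ that are not repeated. Therefore
$$
\mathbb P\bigl(x\in Z(c,c')\bigr)\le2R^{-r}+m(2\rho+1)^r\,\mathbb E\,|Q_\lambda|^{-1}.
$$
The vector $\lambda$ takes fewer than $(2R)^r$ values, each with probability $|Q_\lambda|R^{-2r}$. Thus $\mathbb E\,|Q_\lambda|^{-1}\le2^rR^{-r}$, and the lemma follows.
\end{proof}

\subsection{A sparse graph of centres}

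For $c,c'\in V$ let $A(c,c')$ be the area of the plane region
$$
\bigcup_{x\in V}\ [0,P^-(x,c)]\times[0,P^+(x,c')].
$$
The areas of the individual rectangles, summed over all $x$, $c$ and $c'$, add up to $n$. When $r\ge2$ the rectangles overlap heavily.

\begin{lemma}\label{lem:area}
We have $\displaystyle\sum_{c,c'}A(c,c')\le Cn\,\frac{(\log R)^r}{R^{r-1}}$.
\end{lemma}

\begin{proof}
Fix $(c,c')$. Sort the chambers $x$ with $P^-(x,c)>0$ into classes according to the integer part of $\log_2P^-(x,c)$. By \eqref{eq:support} there are at most $CR$ classes. In each class choose a chamber $z$ maximizing $P^+(z,c')$, and let $Z(c,c')$ be the set of chosen chambers.

All the rectangles of the class of $z$ are contained in $[0,2P^-(z,c)]\times[0,P^+(z,c')]$. Hence
$$
A(c,c')\le2\sum_{z\in Z(c,c')}P^-(z,c)P^+(z,c').
$$
Now apply Lemma~\ref{lem:mid} with $m=CR$.
\end{proof}

\begin{proposition}\label{prop:sparse}
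Let $R\ge2$ and $n\ge R^{2r}$. For a suitable constant $C$, put
$$
\eps=C\,\frac{(\log R)^{r+2}}{R^{r-1}} .
$$
There are a graph $H$ whose vertex set is a subset of $V$, a map $\pi\colon V\to V(H)$, and a set $B$ of edges of $G$ such that:
\begin{enumerate}
\item[(i)] $|E(H)|+|B|\le\eps n$ and $|V(H)|\le2\eps n$;
\item[(ii)] $\dist_G(x,\pi(x))\le CR$ for every $x$, and the ends of each edge of $H$ are at distance at most $CR$ in $G$;
\item[(iii)] $\dist_H(\pi(x),\pi(y))\le4$ for every edge $\{x,y\}$ of $G$ outside $B$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\xi^+_c$ and $\xi^-_c$, for $c\in V$, be independent and uniform in $[0,1]$. Put $L=2r\log R$ and define the sets of centres of $x$ by
$$
U^\pm(x)=\{c\in V:\xi^\pm_c<LP^\pm(x,c)\}.
$$
Each of these sets is empty with probability at most $e^{-L}$. Call $x$ \emph{good} if both are nonempty. Let $B$ consist of the edges $\{x,y\}$ of $G$ that have an end which is not good, or for which $U^+(x)\cap U^+(y)$ and $U^-(x)\cap U^-(y)$ are both empty. By Lemma~\ref{lem:overlap}, an edge belongs to $B$ with probability at most $4e^{-L}+e^{-L/2}\le5R^{-r}$.

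Let $F=\bigcup_xU^-(x)\times U^+(x)\subset V^2$. If $(c,c')\in F$, then the point $L^{-1}(\xi^-_c,\xi^+_{c'})$ lies in the region of area $A(c,c')$. This has probability at most $L^2A(c,c')$. By Lemma~\ref{lem:area},
$$
\mathbb E\bigl(|F|+|B|\bigr)\le L^2\sum_{c,c'}A(c,c')+5dnR^{-r}\le\eps n .
$$
Fix an outcome with $|F|+|B|\le\eps n$.

The vertices of $H$ are the chambers occurring in a pair of $F$, together with the chambers that are not good. Its edges are the pairs of $F$ with distinct entries, taken without order. Every chamber that is not good is an end of an edge in $B$, so (i) holds. Let $\pi(x)$ be any element of $U^-(x)$ if $x$ is good, and put $\pi(x)=x$ otherwise. Then (ii) follows from \eqref{eq:support}.

If $x$ is good, every element of $U^-(x)\cup U^+(x)$ is within distance two of $\pi(x)$ in $H$. The ends of an edge outside $B$ are good and have a centre in common. This gives (iii).
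\end{proof}

Note that the edges of $H$, the edges in $B$ and the pairs $\{x,\pi(x)\}$ form a graph on $V$ with at most $(1+\eps)n$ edges. Its metric is bi-Lipschitz to that of $G$, with a constant independent of $n$. Letting first $n$ and then $R$ tend to infinity gives the statement on combinatorial cost made in the introduction.

\subsection{Counting: end of the proof of Theorem~\ref{thm:main}}\label{sec:end}

We first count the possible chamber graphs $G$ with exactly $n$ vertices, for large $n$. Take
$$
R=\bigl\lceil(\log n)^{1/r}(\log\log n)^2\bigr\rceil .
$$
Then $n\ge R^{2r}$ and $\eps\le1$. Since $r\ge2$, we also have
\begin{equation}\label{eq:balance}
\eps\log n\le C(\log n)^{1/r}(\log\log n)^{4-r}\le CR .
\end{equation}
Put $k=\lceil\eps n\rceil$ and choose $H,\pi,B$ as in Proposition~\ref{prop:sparse}. By (ii), the degrees of $H$ and the sizes of the fibres of $\pi$ are at most $M=e^{CR}$. Up to isomorphism, $G$ is determined by the following data.

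\begin{enumerate}
\item The graph $H$, with its vertices numbered from $1$ to $2k$ after adding isolated vertices. There are at most $(4k^2+1)^k$ choices.
\item The sizes of the fibres of $\pi$. There are at most $2^{n+2k}$ choices. We number $V$ from $1$ to $n$, one fibre after another, so that $\pi$ is now known.
\item The set $B$. There are at most $(n^2+1)^k$ choices.
\item For each $x\in V$, its neighbours along edges outside $B$. By (iii) they lie in a known set of at most $5M^5$ vertices. There are at most $(5M^5+1)^{dn}$ choices in all.
\end{enumerate}
The logarithm of the product is at most $C(k\log n+nR)$, which is at most $CnR$ by \eqref{eq:balance}.

There are at most $(r+1)^{dn}$ ways to label the edges of $G$ by their types. The labelled graph determines $X$, which is obtained by taking one simplex for each vertex of $G$ and gluing panels as the edges prescribe. So at most $e^{CnR}$ type-preserving quotients have $n$ chambers.

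Finally, let $X=\Gamma\backslash\Delta$ be any $(r,D)$-complex with at most $n$ chambers. The type-preserving subgroup $\Gamma_0$ of $\Gamma$ is normal and has index at most $j=(r+1)!$. Thus $X$ is the quotient of $X_0=\Gamma_0\backslash\Delta$ by a group of at most $j$ automorphisms, and $X_0$ has at most $jn$ chambers. An automorphism of $X_0$ is determined by a permutation of the types and an automorphism of the chamber graph. Following a spanning tree, we see that this graph has at most $jn\,d^{jn}$ automorphisms. Each $X_0$ therefore gives rise to at most $e^{Cn}$ complexes $X$. Summing the previous bound over the possible sizes of $X_0$ proves Theorem~\ref{thm:main}.\qed

\medskip
For Corollary~\ref{cor:subgroups}, put $X=\Gamma\backslash\Delta$. A subgroup of index $m$ in $\Gamma$ is determined by an $(r,D)$-complex $Y$ with $m$ times as many chambers as $X$, a cellular covering map $Y\to X$, and a base chamber in $Y$. Theorem~\ref{thm:main} bounds the number of choices for $Y$. The covering map is determined by its restrictions to the chambers, so the map and the base chamber contribute a factor at most exponential in $m$.\qed

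\end{document}
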